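\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ftheorem}{Theorem}
\renewcommand{\theftheorem}{\Alph{ftheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fexample}[ftheorem]{Example}
\newtheorem{fremark}[ftheorem]{Remark}

\newcommand{\HH}{\mathbb H}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\half}{\tfrac12}

\begin{document}

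\title{The spherical unitary dual of affine Hecke algebras\\ of type $C_n$ with arbitrary parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the spherical unitary modules with real central character of the graded affine Hecke algebra of type $C_n$, for every $n$ and every real value $m$ of the ratio of the parameters. The answer is an explicit parity condition on two decompositions of the central character into strings. Every such module is built from a spherical cuspidal module by unitary induction, complementary series and limits. The proof uses the exotic Deligne-Langlands correspondence and a pair of highest derivative functors, which preserve unitarity and change $m$ by $\pm\frac12$.
\end{abstract}

\section*{Introduction}

Let $\HH_{n,m}$ be the graded affine Hecke algebra of type $C_n$ with parameter $m\in\R$ (\S\ref{s:alg}), and let $W_n$ be its Weyl group. For $\nu\in\R^n$ there is a unique simple module $L_m(\nu)$ with central character $\nu$ which is spherical, i.e.\ contains the trivial $W_n$-type. In this paper we determine when $L_m(\nu)$ is unitary.

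Ciubotaru and Kato \cite{CK} located the tempered modules in the exotic Deligne-Langlands correspondence of \cite{K1}. They deduced the classification, expected since \cite{HO}, of the spherical cuspidal modules. These are the $L_m(\nu)$ which become discrete series under the Iwahori-Matsumoto involution, and they form a finite subset of the spherical unitary dual. The whole spherical unitary dual is known for $m=0,\frac12,1$, the values attached to the split classical $p$-adic groups, by Barbasch-Moy \cite{BM2}, Barbasch \cite{Ba} and Mui\'c-Tadi\'c \cite{MT}. We know of no classification in all ranks for any other positive value of $m$.

To state the result, we need some combinatorics. The \emph{string} of length $\ell\ge1$ and center $x$ is
$$\{x-\tfrac{\ell-1}2,\ x-\tfrac{\ell-3}2,\ \dots,\ x+\tfrac{\ell-1}2\}.$$
We identify a string with its negative, and so take $x\geq 0$. A \emph{tail} is a set $\{m,m+1,\dots,m+r-1\}$ with $r\ge0$. By convention its length and center are $\infty$. For a string or tail $A$ and an integer $\ell\geq1$, define the set of \emph{thresholds}
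$$D(A,\ell)=\begin{cases}
\{\,|x_A-j| \ :\ j=\frac{|\ell_A-\ell|}2+1,\ \frac{|\ell_A-\ell|}2+2,\dots,\frac{\ell_A+\ell}2\,\}&\text{for a string},\\[1mm]
\{\,|m+r+j|\ :\ j=-\frac{\ell-1}2,\ -\frac{\ell-3}2,\dots,\frac{\ell-1}2\,\}&\text{for a tail}.
\end{cases}$$
A string $B$ is \emph{linked} to $A$ if $x_B\in D(A,\ell_B)$. A \emph{system} is a finite family of strings, possibly together with one tail, no two members of which are linked. Up to signs, the multiset of coordinates of $\nu$ is the union of a unique system $\cS^+(\nu)$ without tail, and of a unique system $\cS^-(\nu)$ with a tail (Lemma \ref{l:systems}).

We call a system \emph{admissible} if, for every member $A$, every $\ell$ and every $d\in D(A,\ell)$, the set
$$\cC(A,\ell,d)=\{\text{members }B\ne A\ :\ \ell_B=\ell,\ d<x_B\le x_A\}$$
has an even number of elements, and each of its elements satisfies $x_B+d<1$. Repeated strings count as distinct members.

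\begin{ftheorem}[=Theorem \ref{t:main}]\label{fmain}
Let $m\in\R$ and $\nu\in\R^n$. The module $L_m(\nu)$ is unitary if and only if both $\cS^+(\nu)$ and $\cS^-(\nu)$ are admissible.
\end{ftheorem}

\begin{fexample}[$n=2$]
Let $0\le\nu_1\le\nu_2$ with $\nu_2\pm\nu_1\neq1$ and $\nu_1,\nu_2\neq|m|$. Then $L_m(\nu)$ is unitary exactly in the following three regions:
$$\nu_1+\nu_2<1,\ \nu_2<|m|;\qquad \nu_1+\nu_2<1,\ \nu_1>|m|;\qquad \nu_2-\nu_1>1,\ \nu_2<|m|.$$
The last region is empty for the split groups. It grows without bound with $|m|$.
\end{fexample}

The necessity of admissibility rests on the following result, which applies to all modules, spherical or not. Let $\chi_k^+=((1^k),\emptyset)$ and $\chi_k^-=(\emptyset,(1^k))$ be the two characters of $W_k$ that restrict to the sign character of $\mathfrak S_k$.

\begin{ftheorem}[=Theorem \ref{t:der}]\label{fder}
Let $M$ be an $\HH_{n,m}$-module in which $\chi^\pm_{k+1}$ does not occur. Then $\operatorname{Hom}_{W_k}(\chi^\pm_k,M)$ is a module over $\HH_{n-k,\,m\pm1/2}$. It is unitary if $M$ is.
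\end{ftheorem}

These functors change $m$, so the proof of Theorem \ref{fmain} treats all real parameters together. The proof of sufficiency is constructive.

\begin{ftheorem}[=Corollaries \ref{c:relevant} and \ref{c:construct}]
\leavevmode
\begin{enumerate}
\item[(i)] The module $L_m(\nu)$ is unitary if and only if its invariant form is positive on the $W_n$-types $(\alpha,\beta)$ for which $\beta$ is empty or $\alpha$ has at most one row.
\item[(ii)] Every unitary $L_m(\nu)$ is obtained from a spherical cuspidal module with generic parameter by unitary induction, complementary series and limits.
\end{enumerate}
\end{ftheorem}

\begin{fremark}
Several ideas below have antecedents. Theorem \ref{fder} is an analogue of Bernstein's theorem on the highest shifted derivative for $GL(n)$ \cite{Be}. Barbasch \cite{Ba} tests unitarity on a short list of $W$-types and removes strings by deformation. Inducing with a known complementary series in order to prove non-unitarity is a method of Tadi\'c \cite{T1,MT}. Proposition \ref{p:resolvent} is related to Hermite's stability criterion for polynomials.

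The non-spherical unitary dual of $\HH_{n,m}$ is not determined here. For classical $p$-adic groups, where $2m\in\Z$, the unitary dual is known in corank at most four \cite{T2,LLW} and for special central characters \cite{AM,Lo}. For generic representations see \cite{LMT,C2}, and for exceptional types with unequal parameters see \cite{C1}.
\end{fremark}

The paper is organized as follows. In \S1 we introduce the two systems and compute the relevant part of the $W$-structure of $L_m(\nu)$. In \S2 we prove Theorem \ref{fder} and derive a parity condition from it. We prove Theorem \ref{fmain} in \S3, and list some consequences in \S4.

\section{Preliminaries}

\subsection{The algebra $\HH_{n,m}$ and its spherical modules}\label{s:alg}

The group $W=W_n$ acts on $\R^n$ by signed permutations. Let $t_k$ be the $k$-th sign change and $s_{kj}$ the transposition. Put $s_k=s_{k,k+1}$, $\bar s_{kj}=t_ks_{kj}t_k$ and $w_0=t_1\cdots t_n$. We embed $W_k$ in $W_n$ on the last $k$ coordinates. The irreducible representations of $W_n$ are labelled by bipartitions, with $((n),\emptyset)$ the trivial one.

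The algebra $\HH=\HH_{n,m}$ of \cite{L} is generated by $\C[W]$ and commuting elements $\epsilon_1,\dots,\epsilon_n$. Each simple reflection commutes with the $\epsilon_j$ that it fixes, and
$$s_k\epsilon_k-\epsilon_{k+1}s_k=1,\qquad t_n\epsilon_n+\epsilon_nt_n=2m .$$
Descending induction on $k$ gives
\begin{equation}\label{e:JM}
t_k\epsilon_k+\epsilon_kt_k=2m+t_kX_k,\qquad X_k=\sum_{j>k}(s_{kj}+\bar s_{kj}).
\end{equation}
Hermitian forms are always invariant for the star operation $w^*=w^{-1}$, $\epsilon_k^*=w_0\epsilon_kw_0$ (see \cite{BM1}). Throughout we put
$$\mu=m-\half .$$

Let $\pi\in\C[W]$ be the averaging idempotent. The algebra $\pi\HH\pi$ is identified with the center $\C[\epsilon]^W$. By Macdonald's formula, the value of $\pi f\pi$ at $\nu$, for $f\in\C[\epsilon]$, is
\begin{equation}\label{e:mac}
\frac1{|W|}\sum_{w\in W}(fc)(w\nu),\qquad c(\nu)=\prod_i\Big(1+\frac m{\nu_i}\Big)\prod_{i<j}\Big(1+\frac1{\nu_i-\nu_j}\Big)\Big(1+\frac1{\nu_i+\nu_j}\Big).
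\end{equation}
For real $\nu$, the value of $\pi h_2^*h_1\pi$ at $\nu$ defines a Hermitian form $(h_1\pi,h_2\pi)$ on $\HH\pi$. The quotient by its radical is $L_m(\nu)$. We write $\one$ for the image of $\pi$, so that $(\one,\one)=1$.

\begin{definition}
Let $\cF^+$ be the set of $W$-types $(\alpha,\emptyset)$. Let $\cF^-$ be the set of $W$-types $(\alpha,\beta)$ in which $\alpha$ has at most one row. We say that $(\nu,m)$ is \emph{$\pm$-positive} if the form on $L_m(\nu)$ is positive definite on every isotypic component whose type lies in $\cF^\pm$.
\end{definition}

We shall use two standard facts (see \cite{BM1,BM2}).
\begin{enumerate}
\item[(F1)] The form on each isotypic component is given by a finite Gram matrix with entries polynomial in $(\nu,m)$. Hence positivity is a closed condition. The signature on a $W$-type is constant along any path on which the multiplicity of that type is constant.
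\item[(F2)] A string of length $\ell$ defines a one-dimensional module, trivial on $\mathfrak S_\ell$, of the graded Hecke algebra of $GL(\ell)$. Let $\tau$ be this module with center $0$, or the $GL(2\ell)$-module induced from two such modules with centers $\pm x$, $0\le x<\frac12$. Then $\tau$ is unitary. The induced module $\operatorname{Ind}(\tau\boxtimes L_m(\nu))$ carries an invariant form, and as a Hermitian $W$-module it is induced from $\tau\boxtimes L_m(\nu)$.
\end{enumerate}

\subsection{Strings and systems}\label{s:strings}

The \emph{endpoints} of a string $A$ are
$$v_A=\half\ell_A-x_A,\qquad u_A=\half\ell_A+x_A .$$
Thus $u_A+v_A=\ell_A$, and we write $A=(v_A,u_A)$. The endpoints of a tail are $v_A=\mu+r$ and $u_A=\infty$. A string is \emph{narrow} if $x_A<\frac12$, and \emph{wide} if $x_A>\frac12$.

Put $i=\frac12(\ell_A+\ell)-j$ in the definition of the thresholds of a string. Then, for strings and tails alike,
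\begin{equation}\label{e:thr}
D(A,\ell)=\{\,|v_A+\half\ell-i|\ :\ i\in\Z,\ 0\le i<\min(\ell_A,\ell)\,\}.
\end{equation}
Consequently $A$ and $B$ are linked if and only if
\begin{equation}\label{e:link}
e+e'\in\Z\ \text{ and }\ 0\le e+e'<\min(\ell_A,\ell_B)\quad\text{for some endpoints $e$ of $A$ and $e'$ of $B$.}
\end{equation}
For two strings, this says that $A$ is linked to $B$ or to $-B$ in the sense of Zelevinsky. Two narrow strings are never linked.

Define
$$\Gamma_+(z)=\prod_{i=1}^n\frac{(z+\frac12)^2-\nu_i^2}{(z-\frac12)^2-\nu_i^2},\qquad \Gamma_-(z)=\frac{\mu+z}{\mu-z}\,\Gamma_+(z).$$
For fixed $m$, either function determines $\nu$ up to $W$. If $\nu$ is a union of strings (for the sign $+$), or of strings and a tail (for the sign $-$), then the product telescopes:
\begin{equation}\label{e:gamma}
\Gamma_\pm(z)=\prod_e\frac{e+z}{e-z},
\end{equation}
where $e$ runs over the finite endpoints.

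\begin{lemma}\label{l:systems}
The systems $\cS^+(\nu)$ and $\cS^-(\nu)$ exist and are unique.
\end{lemma}

\begin{proof}
Start with any decomposition of $\nu$. If two members are linked as in \eqref{e:link}, replace them by the string with endpoints $e,e'$ and the member formed by the other two endpoints. We discard a string of length $0$. This \emph{merging} either increases $r$, or fixes $r$ and increases the sum of the squares of the finite lengths. So it terminates.

In a system no two endpoints have sum zero. Hence \eqref{e:gamma} determines the multiset of endpoints. Let $e+e'$ be the least non-negative integer that is a sum of two endpoints. By \eqref{e:link}, the system contains a string with endpoints $e,e'$. Remove it and proceed by induction.
\end{proof}

The strings common to $\cS^+(\nu)$ and $\cS^-(\nu)$, counted with multiplicity, are called \emph{mobile}. All other members, including the tail, are called \emph{rigid}.

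\begin{definition}
A \emph{chain} is a sequence $w_0=\mu,\ w_1,\dots,w_{2h},\ w_{2h+1}=\infty$ such that the numbers $\ell_i=w_{i-1}+w_i$ are integers for $i\le 2h$, and $0\le\ell_1<\ell_2<\dots<\ell_{2h}$. We write $R_i$ for the string (or tail) with endpoints $w_{i-1},w_i$. We omit $R_1$ if $\ell_1=0$.
\end{definition}

In a chain, $w_{i+1}\geq w_{i-1}+1$, and all finite $w_i$ lie in $\Lambda=(\mu+\Z)\cup(-\mu+\Z)$.

\begin{lemma}\label{l:chain}
There is a chain such that the rigid members of $\cS^+(\nu)$ are $R_2,R_4,\dots,R_{2h}$, and those of $\cS^-(\nu)$ are $R_1,R_3,\dots,R_{2h+1}$.
\end{lemma}

\begin{proof}
If $-\mu$ is an endpoint of $\cS^+(\nu)$, add to $\cS^-(\nu)$ an empty string with endpoints $\pm\mu$. By \eqref{e:gamma}, the finite endpoints of $\cS^-(\nu)$ are then those of $\cS^+(\nu)$ together with $\mu$.

Delete the mobile strings, and regard the remaining members as edges joining their endpoints. We obtain a path from $\mu$ to $\infty$ and possibly some cycles, with edges alternating between the two systems. Adjacent edges have different lengths, since otherwise they would be the same string. No edge is shorter than both of its neighbours, since these would be linked by \eqref{e:link}. Hence there are no cycles, and the lengths increase along the path.
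\end{proof}

\subsection{The $W$-structure of $L_m(\nu)$}

Let $h_k$ and $s_\alpha$ be the complete symmetric functions and the Schur functions.

\begin{proposition}\label{p:Wstr}
Let $\lambda$ and $\rho$ be the partitions formed by the lengths of the strings in $\cS^+(\nu)$ and $\cS^-(\nu)$, respectively.
\begin{enumerate}
\item The $W$-module $L_m(\nu)$ depends only on $\lambda$ and $\rho$.
\item The multiplicity of $(\alpha,\emptyset)$ is the coefficient of $s_\alpha$ in $\prod_ih_{\lambda_i}$.
\item The multiplicity of $(\alpha,\beta)\in\cF^-$ is the coefficient of $s_\beta$ in $\prod_i(h_0+h_1+\dots+h_{\rho_i})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $V$ be a symplectic space of dimension $2n$. The exotic nilcone consists of the pairs $X=(\eta,\xi)$, where $\eta\in V$ and $\xi$ is a self-adjoint nilpotent endomorphism. The subspace $\C[\xi]\eta$ is isotropic. Let $r(X)$ be its dimension. Let $\lambda(X)\cup\lambda(X)$ and $\rho(X)\cup\rho(X)$ be the Jordan types of $\xi$ on $V$ and on $(\C[\xi]\eta)^\perp/\C[\xi]\eta$. We quote three results.

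\begin{enumerate}
\item[(E1)] These invariants determine the $Sp(V)$-orbit of $X$. The closure order is given by comparing the sums $\lambda_1+\dots+\lambda_k$ and $r+\rho_1+\dots+\rho_k$, for all $k\ge0$ \cite[Lemma 2.5 and \S6]{AH}.

\item[(E2)] Grade $V$ by the numbers $\pm\nu_i$. Let $X$ be generic among the pairs with $\eta$ of degree $m$ and $\xi$ of degree $1$. The standard module attached to $X$ is simple and contains the sign $W$-type. As a $W$-module it is the total homology of the exotic Springer fiber $\mathcal E_X$. This holds for all real $m$ (\cite{K1}, \cite[\S1.3]{CK}). After the Iwahori-Matsumoto involution, we get $L_m(\nu)\cong H^\bullet(\mathcal E_X)$ as $W$-modules, with $H^0$ trivial.

\item[(E3)] The multiplicity of $(\alpha,\beta)$ in $H^\bullet(\mathcal E_X)$ is the total dimension of the stalk at $X$ of the IC sheaf of the orbit $(\alpha,\beta)$ \cite{K1,K2}. It equals the corresponding dimension for the enhanced nilcone \cite{K3,SS}. The latter is computed as follows \cite[Proposition 4.6]{AH}. Take an $n$-dimensional space $U$ with a pair $(\eta,\xi)$, such that $\xi$ has type $\lambda(X)$ on $U$ and type $\rho(X)$ on $U/\C[\xi]\eta$. The stalk is the cohomology of the variety of $\xi$-stable subspaces $U'\ni\eta$ of dimension $|\alpha|$, with coefficients in $\mathsf{IC}_\alpha(\xi|_{U'})\otimes\mathsf{IC}_\beta(\xi|_{U/U'})$.
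\end{enumerate}

Let $X$ be as in (E2). A graded symplectic space with a self-adjoint operator of degree $1$ is a sum of dual pairs of graded Jordan blocks. Applied to $V$, this decomposes $\nu$ into strings with lengths $\lambda(X)$. Applied to $(\C[\xi]\eta)^\perp/\C[\xi]\eta$, it decomposes $\nu$ into a tail with $r=r(X)$ and strings with lengths $\rho(X)$.

Merging does not decrease the sums in (E1). So the sums for $X$ are at most those for $\cS^\pm(\nu)$. On the other hand, each of $\cS^\pm(\nu)$ arises from some homogeneous pair, and this pair lies in the closure of the orbit of $X$. Thus $\lambda(X)=\lambda$ and $\rho(X)=\rho$. This proves 1.

The stalk of $\mathsf{IC}_\alpha$ at a nilpotent matrix of type $\lambda$ has dimension $\langle s_\alpha,h_\lambda\rangle$. With $U'=U$ in (E3), this proves 2. If $\alpha=(a)$, then $\mathsf{IC}_\alpha$ is constant. The cohomology in (E3) is then the stalk at $U/\C[\xi]\eta$ of the convolution of $\mathsf{IC}_{(a-r)}$ and $\mathsf{IC}_\beta$. Its dimension is $\langle h_{a-r}s_\beta,h_\rho\rangle$, which proves 3.
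\end{proof}

Fix a sign. We call a system \emph{positive} if it equals $\cS^\pm(\nu)$ for some $\pm$-positive $(\nu,m)$.

\begin{corollary}\label{c:ops}
The following operations preserve positivity.
\begin{enumerate}
\item[(O1)] Moving the centers of the strings of the system (and $m$, if there is a tail) without creating links, and passing to a limit of such a motion.
\item[(O2)] Adding to $\nu$ a string with center $0$, or two equal narrow strings.
\item[(O3)] Deleting from the system a string with center $0$, or two equal narrow strings.
\end{enumerate}
Unitarity is preserved by {\rm(O2)}. It is also preserved by {\rm(O1)} for mobile strings, provided that no link is created in either system before the limit.
\end{corollary}

\begin{proof}
For (O1), use (F1) and Proposition \ref{p:Wstr}.

For (O2), let $M=\operatorname{Ind}(\tau\boxtimes L_m(\nu))$ be as in (F2). A type in $\cF^\pm$ occurs in $M$ only through types of $L_m(\nu)$ in $\cF^\pm$. So $M$ is positive on $\cF^\pm$ if $L_m(\nu)$ is, and $M$ is unitary if $L_m(\nu)$ is. The spherical vector of $M$ generates a module whose quotient by the radical is the new spherical module.

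For (O3), let $\nu$ be the smaller parameter. By Proposition \ref{p:Wstr} and Pieri's rule, each type in $\cF^\pm$ has the same multiplicity in $M$ as in the spherical subquotient of $M$. So $M$ is positive on $\cF^\pm$. Every type of $L_m(\nu)$ in $\cF^\pm$, tensored with the trivial type of $\tau$, induces to a representation containing a type in $\cF^\pm$. Hence $L_m(\nu)$ is positive on $\cF^\pm$.
\end{proof}

\section{Some signature calculations}

\subsection{Highest derivatives}

\begin{theorem}\label{t:der}
Let $M$ be an $\HH_{n,m}$-module, and let $k<n$. Assume that $\chi^\pm_{k+1}$ does not occur in $M|_{W_{k+1}}$. Let $M'$ be the $\chi_k^\pm$-isotypic subspace of $M$.

Then the signed permutations of the first $n-k$ coordinates, together with the operators $\epsilon_i-\frac12$ for $i\le n-k$, define an action of $\HH_{n-k,\,m\pm1/2}$ on $M'$. An invariant Hermitian form on $M$ restricts to an invariant Hermitian form on $M'$.
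\end{theorem}

\begin{proof}
These operators commute with $W_k$, so they preserve $M'$. Only the relation between $t=t_{n-k}$ and $\epsilon=\epsilon_{n-k}$ needs to be checked.

The element $X=X_{n-k}$ is the Jucys-Murphy element for $W_k\subset W_{k+1}$. It acts by twice the content of the added box. The element $t$ acts by $+1$ or $-1$, according as this box is added to the first or to the second partition.

By assumption, the box is not added at the bottom of the column $(1^k)$. So it is added either to the right of the column, with content $1$, or to the empty partition, with content $0$. Hence $X=1\pm t$ on $M'$. Now \eqref{e:JM} gives
$$t(\epsilon-\half)+(\epsilon-\half)t=2m+tX-t=2m\pm1 .$$

Finally, $w_0$ is the product of the longest elements of $W_{n-k}$ and $W_k$, and the second factor acts on $M'$ by a sign. So the two star operations agree on $M'$.
\end{proof}

\begin{corollary}\label{c:shift}
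Subtract $\frac12$ from all endpoints of a positive system, and discard the strings whose length becomes $0$. The result is a positive system.
\end{corollary}

\begin{proof}
The result is a system by \eqref{e:link}. Write the given system as $\cS^\pm(\nu)$, and let $k$ be its number of strings. If $k=n$, no string survives and there is nothing to prove. So let $k<n$.

The module $L=L_m(\nu)$ is a subquotient of the module $I$ induced from the one-dimensional modules attached to the members. Here the tail corresponds to the trivial $\HH_{r,m}$-module. Each string contributes at most one row to either partition of a $W$-type of $I$, and the tail contributes nothing to the second partition. So $\chi^\pm_{k+1}$ does not occur in $I$, and Theorem \ref{t:der} applies to $I$ and $L$.

We compute the weights of $I'$. Restrict $I$ to the parabolic subalgebra of type $GL(n-k)\times C_k$. In each step of the Mackey filtration, every string $\{a,\dots,b\}$ gives a substring $\{a',\dots,b'\}$ to the factor $C_k$. It gives the weights $b,\dots,b'+1$ and $-a,\dots,-a'+1$ to the other factor. The type $\chi_k^\pm$ occurs only if each substring is a single point and the tail gives nothing to $C_k$.

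After we subtract $\frac12$, the weights coming from the string are, up to signs, $a+\frac12,\dots,b-\frac12$. Those coming from the tail form a tail for $m-\frac12$, with the same $r$. So the central character $\nu'$ of $L'$ is that of the shifted system.

By Proposition \ref{p:Wstr}, $L'$ has a one-dimensional space of spherical vectors. It comes from the type $((n-k+1,1^{k-1}),\emptyset)$ for the sign $+$, and from $((n-k),(1^k))$ for the sign $-$. The types of $L'$ in $\cF^\pm$ come only from types of $L$ in $\cF^\pm$, so $L'$ is positive on them. Hence $(\nu',m\pm\frac12)$ is $\pm$-positive.
\end{proof}

\subsection{The $W$-types next to the trivial one}

\begin{proposition}\label{p:resolvent}
If $(\nu,m)$ is $\pm$-positive, then
$$\Gamma_\pm'(z)\le\frac{\Gamma_\pm(z)^2-1}{2z}$$
for all real $z\neq0$ at which $\Gamma_\pm$ is finite.
\end{proposition}

\begin{proof}
We work in the space of $W_{n-1}$-invariants of $L_m(\nu)$. It is stable under $t=t_1$ and $y=\epsilon_1+\frac12$. On this space $1+t+X_1=2n\pi$. So \eqref{e:JM} becomes
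\begin{equation}\label{e:ty}
ty+yt=2\mu+2n\pi .
\end{equation}

For generic real $z$, put $f_z=(z-y)^{-1}\one$ and $\Psi(z)=2n(f_z,\one)$. We claim that
$$\Psi(z)=\frac{z+\mu}{z}\,\big(\Gamma_+(z)-1\big).$$
For generic $\nu$, formula \eqref{e:mac} shows that both sides vanish at infinity and have the same simple poles and residues, at $z=\frac12\pm\nu_i$. The claim for all $\nu$ follows by continuity of the expansions at infinity.

Apply \eqref{e:ty} to $f_z$. This gives $(z+y)tf_z=(1+\Psi(z))\one+2\mu f_z$, and hence
$$tf_z=\frac\mu z\,f_z-\frac{z+\mu}z\,\Gamma_+(z)\,f_{-z}.$$

The element $w_0$ acts as $t$ on our space. So $y$ is self-adjoint for the form $\langle a,b\rangle=(ta,b)$, and therefore
$$2n\langle f_z,f_z\rangle=-\Psi'(z),\qquad 2n\langle f_{-z},f_z\rangle=\frac{\Psi(-z)-\Psi(z)}{2z}.$$
Since $(f_z,f_z)=\langle tf_z,f_z\rangle$, we obtain
\begin{align*}
n\,(f_z\pm tf_z,\ f_z\pm tf_z)&=-\frac{\mu\pm z}z\,\Psi'(z)+\frac{z+\mu}{z}\,\Gamma_+(z)\,\frac{\Psi(z)-\Psi(-z)}{2z}\\
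&=\Big(\frac{\mu\pm z}z\Big)^2\Big(\frac{\Gamma_\pm(z)^2-1}{2z}-\Gamma_\pm'(z)\Big).
\end{align*}
In the last step we used $\Gamma_\pm(-z)=\Gamma_\pm(z)^{-1}$. For the sign $-$, we also used $\Psi(z)=\frac{\mu-z}z(\Gamma_-(z)-1)-2$.

The vector $f_z+tf_z$ lies in the types $((n),\emptyset)$ and $((n-1,1),\emptyset)$. The vector $f_z-tf_z$ lies in the type $((n-1),(1))$. This proves the inequality for generic $z$, and the rest follows by continuity.
\end{proof}

\subsection{A parity condition}

\begin{definition}
A \emph{probe} of a member $A$ is a number $p\in-v_A+\Z_{\ge0}$ with $v_A<p<u_A$. Another member $B$ \emph{covers} this probe if
$$v_A<v_B<p<u_B .$$
\end{definition}

A string has a probe exactly when it is wide. Its largest probe is then $u_A-1$.

Probes are a reformulation of thresholds. Let $v_A<v_B$, and let $i$ be an integer with $0\le i<\min(\ell_A,\ell_B)$. Then $p=i-v_A$ is a probe of $A$ covered by $B$ if and only if
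\begin{equation}\label{e:res}
v_A+v_B<i<\min(u_A+v_B,\ u_B+v_A).
\end{equation}
Every covered probe arises in this way. Condition \eqref{e:res} is symmetric in $A$ and $B$. For two strings it reads $|x_A-x_B|<j<x_A+x_B$, where $j=\frac12(\ell_A+\ell_B)-i$. In all cases, \eqref{e:res} says that the member with the smaller center lies in the set $\cC$ attached to the other member and to the $i$-th threshold in \eqref{e:thr}. Equality in one of the inequalities of \eqref{e:res} means a link.

\begin{proposition}\label{p:parity}
In a positive system, every probe is covered by an even number of members.
\end{proposition}

\begin{proof}
Let $p=i-v_A$ be a probe of $A$. Both $A$ and the members covering $p$ have length greater than $i$. After applying Corollary \ref{c:shift} $i$ times, we may therefore assume that $p=-v_A>0$.

Then $\Gamma_\pm(p)=0$ by \eqref{e:gamma}. Proposition \ref{p:resolvent} gives $\Gamma_\pm'(p)<0$. So $\Gamma_\pm$ is positive just to the left of $p$. By \eqref{e:gamma}, the number of endpoints in the interval $(-p,p)$ is even.

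No endpoint equals $p$, and $u_B>p$ whenever $v_B\le-p$. So the members with exactly one endpoint in $(-p,p)$ are those which cover $p$.
\end{proof}

\section{Parameters corresponding to unitary modules}

\begin{theorem}\label{t:main}
For $m\in\R$ and $\nu\in\R^n$, the following are equivalent:
\begin{enumerate}
\item[(a)] $L_m(\nu)$ is unitary;
\item[(b)] $(\nu,m)$ is both $+$-positive and $-$-positive;
\item[(c)] $\cS^+(\nu)$ and $\cS^-(\nu)$ are admissible.
\end{enumerate}
\end{theorem}

It is clear that (a) implies (b). We prove that (b) implies (c) in \S\ref{s:nec}, and that (c) implies (a) in \S\S\ref{s:rigid}--\ref{s:suff}.

\subsection{Positive systems are admissible}\label{s:nec}

A system is \emph{in general position} if $2v_A\notin\Z$ for all members $A$, and $v_A\pm v_B\notin\Z$ for all distinct members $A,B$. By (O1), a positive system can be put in general position by an arbitrarily small perturbation.

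Let $p$ be a probe of $A$ in a positive system in general position. Let $p^*$ be the point of $v_A+\Z$ in the interval $(p-1,p)$, and put $\kappa=\frac12(p+p^*)\in\frac12\Z$. Note that $v_A\le p^*$. We can \emph{cut} $A$ at $p$ in two ways.
\begin{enumerate}
\item[(C1)] Add two copies of the narrow string $(p,p^*+1)$. The member $A$ is replaced by
$$(v_A,p),\qquad(p,p^*+1),\qquad(p^*+1,u_A).$$
\item[(C2)] If $v_A<p^*$, add two copies of the narrow string $(p^*,p)$. The member $A$ is replaced by
$$(v_A,p),\qquad(p^*,p),\qquad(p^*,u_A).$$
\end{enumerate}
We omit $(v_A,p)$ if it has length $0$. In both cases the new family has no links, by \eqref{e:link} and general position. By \eqref{e:gamma} it is the system of the enlarged parameter. So it is positive, by (O2).

Cutting a wide string by (C1) at its largest probe leaves two narrow strings, and at most one other string, whose center is smaller by $\frac12$. By repeating this, with small perturbations, we can \emph{replace any wide string by narrow strings}. By first cutting the tail at a distant probe, we can also \emph{move the tail as far to the right as we wish}, at the cost of adding narrow strings.

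\begin{lemma}\label{l:key}
Let $p$ be a probe of $A$ in a positive system in general position.
\begin{enumerate}
\item If $B$ covers $p$, then $u_B<p+1$.
\item An even number of the members $B$ covering $p$ have $v_B>p^*$, and an even number have $v_B<p^*$.
\item If $B$ covers $p$, then $v_B>p-1$.
\end{enumerate}
\end{lemma}

We note one fact for use in the proof and afterwards. Suppose that $B$ covers $p$ and satisfies the inequalities in 1 and 3, as every narrow string covering $p$ does. Then
\begin{equation}\label{e:classes}
\ell_B=2\kappa\ \text{ if }v_B<p^*,\qquad \ell_B=2\kappa+1\ \text{ if }v_B>p^*.
\end{equation}

\begin{proof}
1. Suppose that $u_B>p+1$. Since $p\geq-v_A>-v_B$, the member $B$ has a probe $q\in(p,p+1)$. The member $A$ does not cover $q$, because $v_A<v_B$. After the cut (C1), exactly one of the three new members covers $q$. This contradicts Proposition \ref{p:parity}.

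2. If $v_A=p^*$, this is Proposition \ref{p:parity}. Otherwise apply that proposition to $p$ twice: as a probe of $A$, and as a probe of $(p^*,u_A)$ after the cut (C2).

3. Suppose that $v_B<p-1$. Then $q=u_B-1$ is a probe of $B$, and it lies in $(p-1,p)$ by part 1.

If $q>p^*$, apply (C2). The member $(p^*,u_A)$ covers $q$, and $u_A\geq p+1>q+1$. After a small perturbation, this contradicts part 1. So $q<p^*$, and hence $\ell_B\le2\kappa-1$.

The number $p-1$ is not a probe of $A$, since $B$ would cover it in violation of part 1. As $p-1>v_A$, this forces $p=-v_A$. So $p$ is the smallest probe of $A$.

Replace all wide strings other than $A$ and $B$ by narrow strings. If there is a tail different from $A$, move it far to the right. By part 2 and \eqref{e:classes}:
\begin{itemize}
\item each probe of $B$ is covered by an even number of narrow strings of each length;
\item the probe $p$ is covered by an odd number of narrow strings of length $2\kappa$, and by an even number of length $2\kappa+1$.
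\end{itemize}

We now clear away the narrow strings of each length $\ell\le2\kappa$. Such a string can only become linked by meeting a probe of $A$ or $B$ at distance less than $\frac12$ from $\ell/2$. There is at most one such probe of $B$. For $A$ there is only $p$, and only when $\ell=2\kappa$. In that case $p$ is nearer to $\kappa$ than $q$ is, because $q<p^*$.

So the narrow strings of length $\ell$ that cover a probe of $B$ can be brought together in pairs by (O1), and deleted by (O3). The remaining narrow strings of length less than $2\kappa$ cover no probe. They can be moved to center $0$ and deleted. After this, the endpoints of all narrow strings lie to the right of $q$. The probe $p$ is still covered by an odd number of narrow strings.

Finally, decrease $x_B$ until $u_B=p$. The probes of $B$ move to the left, and $v_B$ increases to $v=\ell_B-p\le p^*-1$. So no link is created before the end. In the limit, $A$ and $B$ merge into the single member $(v,u_A)$, and the resulting system is positive by (O1). The number $p$ is a probe of this member. Since $v<p-1$, it is covered by an odd number of strings. This contradicts Proposition \ref{p:parity}.
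\end{proof}

\begin{proposition}\label{p:nec}
Every positive system is admissible.
\end{proposition}

\begin{proof}
First assume general position. Suppose that $B$ covers the probe $p=i-v_A$ of $A$. Let $d=|p-\frac12\ell_B|$ be the corresponding threshold in $D(A,\ell_B)$. By parts 1 and 3 of Lemma \ref{l:key}, $B$ is a string and
$$x_B+d=\max(p-v_B,\ u_B-p)<1 .$$
If $A$ is a string, then $d=|x_A-j|$ with $j\ge1$, so $x_A\ge1-d>x_B$.

Thus, whenever \eqref{e:res} holds, the covering member is the one with the smaller center. It follows that $\cC(A,\ell,d)$ is the set of strings of length $\ell$ which cover $p$. This set has even cardinality by Lemma \ref{l:key} and \eqref{e:classes}.

Now take an arbitrary positive system. All its small perturbations in general position are admissible.

Suppose that some $B\in\cC(A,\ell,d)$ has $x_B=x_A$, where $d=|x_A-j|$. Then $j\le x_B+d\le1$. So $j=1$, and $A$ and $B$ are equal wide strings. Perturb the system. Among the strings that were equal to $A$, take the two with the smallest centers. Their sets $\cC$ for $j=1$ differ by exactly one element, which is impossible.

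So there are no such ties, and the sets $\cC(A,\ell,d)$ are unchanged by small perturbations. They are therefore even, and their elements satisfy $x_B+d\le1$. Equality is excluded, since we may increase $x_B$ slightly.
\end{proof}

\subsection{A particular case: no mobile strings}\label{s:rigid}

Given a chain, let $i_0\in\{1,2\}$ be the first index with $\ell_{i_0}>0$. We call the chain \emph{tame} if
$$w_i>w_{i-1}-1\qquad\text{for all }i>i_0 .$$

In a tame chain, let $i_0\le a<b$ with $a\equiv b \pmod 2$. Then both endpoints of $R_b$ exceed $\max(w_{a-1},w_a)-1$. So the sum of an endpoint of $R_a$ and an endpoint of $R_b$ exceeds $\ell_a-1$, and $R_a$ is not linked to $R_b$. Hence every tame chain is the chain of a parameter $\nu=R_2\cup R_4\cup\dots\cup R_{2h}$ without mobile strings.

\begin{proposition}\label{p:tame}
If $\nu$ has no mobile strings and its chain is tame, then $L_m(\nu)$ is unitary.
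\end{proposition}

\begin{proof}
We use induction on $n$. The case $n=0$ is trivial.

In the first two cases below we find a rigid string $R$ with the following two properties. The parameter $\nu_0=\nu\setminus R$ has a tame chain and no mobile strings. For $0\le x<x_R$, the string of length $\ell_R$ and center $x$ is linked to no member of $\cS^\pm(\nu_0)$. Then $L_m(\nu_0)$ is unitary by induction. We add the string at $x=0$ by (O2), and move it to $x=x_R$ by (O1).

\smallskip
{\bf Case 1)} $w_i\le w_{i-1}$ for some $i>i_0$. Take $R=R_i$, which is narrow. The chain of $\nu_0$ is obtained by deleting $w_{i-1}$ and $w_i$. It is tame, because $w_{i+1}>w_{i-1}\geq w_i>w_{i-2}$.

By \eqref{e:thr}, the thresholds of the members of $\cS^\pm(\nu_0)$ for the length $\ell_R$ are distances from $\frac12\ell_R$ to points of $\Lambda$. The number $x_R<\frac12$ is the smallest such distance. So there is no link for $x<x_R$.

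\smallskip
{\bf Case 2)} $w_{i_0}<w_{i_0+1}<\cdots$ and $w_{i_0}\le w_{i_0-1}$. Take $R=R_{i_0}$. Then $w_{i_0-1}=|\mu|$. The chain of $\nu_0$ is
$$\mu,-\mu,w_2,w_3,\dots\quad\text{if }i_0=1,\qquad\qquad \mu,w_3,w_4,\dots\quad\text{if }i_0=2 .$$
It is tame. Every endpoint in $\cS^\pm(\nu_0)$ equals $-|\mu|$ or is at least $|\mu|+1$.

For $x<x_R$, both endpoints of the moving string lie strictly between $-|\mu|$ and $|\mu|$. So every sum in \eqref{e:link} is either negative or greater than $\ell_R$, and there is no link.

\smallskip
{\bf Case 3)} $w_{i_0-1}<w_{i_0}<w_{i_0+1}<\cdots$. These inequalities persist if we vary $m$ slightly and keep the $\ell_i$ fixed. By (F1), we may assume that $2m\notin\Z$.

The strings $R_{2i}=\{\frac12-w_{2i-1},\dots,w_{2i}-\frac12\}$ contain $m$ and are strictly nested. They are the diagonal hooks of a Young diagram $\sigma$, filled with its contents shifted by $m$.

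The main theorem of \cite[\S3.2]{CK} identifies the discrete series with this central character by an algorithm. One repeatedly removes from $\sigma$ the row or column ending in the entry of largest absolute value. By our inequalities, this removes alternately the arm (with the diagonal box) and the leg of each hook, starting from the outermost one. The algorithm then reassembles the hooks. It marks all of them, since the sum of the entries in each is positive.

So the parameter of the discrete series is the open orbit, and the discrete series contains the sign $W$-type \cite[\S4.1]{CK}. In other words, $L_m(\nu)$ is spherical cuspidal. Discrete series are unitary \cite{O}, and the Iwahori-Matsumoto involution preserves unitarity. Hence $L_m(\nu)$ is unitary.
\end{proof}

\subsection{Proof of the main theorem}\label{s:suff}

Assume that $\cS^\pm(\nu)$ are admissible. We prove that $L_m(\nu)$ is unitary, by induction on $n$.

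\medskip\noindent
{\bf Step 1.} \emph{No rigid string belongs to a set $\cC(A,\ell,d)$.}

Suppose that a rigid string $R$ does. If $A$ is mobile, we can form $\cC(A,\ell,d)$ in both systems. The rigid strings have distinct lengths, by Lemma \ref{l:chain}. So the two sets differ exactly by $R$, and they cannot both be even.

If $A$ is rigid, then $d<x_R$ are two distances from $\frac12\ell$ to points of $\Lambda$. They have the form $|\delta+a|$ and $|\delta+b|$, where $\delta=\mu+\frac12\ell$ and $a\neq b$ are integers. Hence $x_R+d\ge1$, contrary to admissibility.

\medskip\noindent
{\bf Step 2.} \emph{Suppose that some $\cC(A,\ell,d)$ is non-empty.}

For this $\ell$, choose such a set, in either system, with $d$ maximal. Let $B,B'$ be its two elements with the smallest centers, $x\le x'$. They are mobile by Step 1, and $x'+d<1$.

The threshold $1-x'\in D(B',\ell)$ exceeds $d$. By maximality,
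\begin{equation}\label{e:empty}
\cC(B',\ell,1-x')=\emptyset .
\end{equation}
As $B$ and $B'$ are not linked, it follows that $x+x'<1$. In particular, $B$ is narrow.

We claim that the center of $B'$ can be moved from $x'$ to $x$ without creating a link in either system. Suppose that some member $A'\neq B'$ has a threshold $d'\in D(A',\ell)$ with $x\le d'<x'$.

If $x_{A'}\ge x'$, then $B'\in\cC(A',\ell,d')$. This contradicts the maximality of $d$.

If $x_{A'}<x'<1$, then $d'=j-x_{A'}$ with $j\geq1$. Hence $j-x'<x_{A'}$, that is, $A'\in\cC(B',\ell_{A'},j-x')$. Admissibility gives $2(j-x')<x_{A'}+(j-x')<1$, so $j<\frac32$. Thus $j=1$ and $\ell_{A'}=\ell$. This contradicts \eqref{e:empty}, and proves the claim.

Next we check that every set $\cC(A',\ell,d')$ with $A'\neq B,B'$ contains both $B$ and $B'$, or neither. If it contains $B'$, then $d'\le d<x$, so it contains $B$. If it contained $B$ alone, then $x\le x_{A'}<x'$ and $d'=j-x_{A'}<x$. This would give $j<x+x'<1$, which is impossible.

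Therefore both systems of $\nu_0=\nu\setminus(B\cup B')$ are admissible, and $L_m(\nu_0)$ is unitary by induction. Add two copies of $B$ by (O2), and move one of them to $B'$ by (O1). This shows that $L_m(\nu)$ is unitary.

\medskip\noindent
From now on, all the sets $\cC(A,\ell,d)$ are empty. By the discussion of \eqref{e:res}, for two members $A,B$ of the same system there is then no integer $i$ with
\begin{equation}\label{e:ind}
0\le i<\min(\ell_A,\ell_B)\quad\text{and}\quad v_A+v_B\le i\le\min(u_A+v_B,\ u_B+v_A).
\end{equation}

\medskip\noindent
{\bf Step 3.} \emph{Suppose that there is a mobile string.}

Let $B$ be a mobile string with the smallest center. We claim that its center can be moved to $0$ without creating a link. Granting this, we conclude by induction, (O2) and (O1).

A member $A\neq B$ with $x_A\ge x_B$ has no threshold in $[0,x_B]$, so it causes no link. Any other member is a rigid string $R$ with $x_R<x_B$. A link with $R$ requires $x_B+x_R\ge\frac12|\ell_B-\ell_R|+1$, that is,
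$$u_B\ge v_R+1\quad\text{and}\quad u_R\ge v_B+1 .$$
Assume these inequalities. If $v_R<v_B$, then $u_R<u_B$, and $i=\ell_R-1$ satisfies \eqref{e:ind} for $R$ and $B$. So $v_B\le v_R\le u_B-1$.

Write $v_R=w_b$ and $u_R=w_{b\pm1}$. Let $a$ be the first index greater than $b$ with $w_a>u_B-1$.

If $w_{a-1}\ge v_B$, then $i=\ell_B-1$ satisfies \eqref{e:ind} for $B$ and $R_a$, which is impossible.

So $w_{a-1}<v_B\le w_b$. The $w_i$ increase along indices of the same parity. Hence $a-1>b$ and $a-1\not\equiv b \pmod 2$. But then $u_R=w_{b\pm1}\le w_{a-1}<v_B$, which is a contradiction. This proves the claim.

\medskip\noindent
{\bf Step 4.} \emph{Suppose that there is no mobile string.}

If $w_a\le w_{a-1}-1$ for some $a>i_0$, then $i=\ell_{a-1}-1$ satisfies \eqref{e:ind} for $R_{a-1}$ and $R_{a+1}$. So the chain is tame, and Proposition \ref{p:tame} applies. This completes the proof of Theorem \ref{t:main}. \hfill$\Box$

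\section{Applications of the classification}

\subsection{Relevant $W$-types and construction of the unitary modules}

The equivalence of (a) and (b) in Theorem \ref{t:main} gives a test on $W$-types which is uniform in $m$.

\begin{corollary}\label{c:relevant}
The module $L_m(\nu)$ is unitary if and only if its form is positive on the types in $\cF^+\cup\cF^-$.
\end{corollary}

Inspecting \S\S\ref{s:rigid}--\ref{s:suff}, we see that the spherical cuspidal modules of \cite{CK} generate the whole spherical unitary dual.

\begin{corollary}\label{c:construct}
Every unitary $L_m(\nu)$ is obtained as follows. Start with a spherical cuspidal module of rank $n'\geq0$ and parameter $m'\notin\frac12\Z$, and take the spherical constituent of its limit as $m'\to m$. Then repeat the following two operations:
\begin{enumerate}
\item induce with one of the unitary modules $\tau$ of {\rm(F2)}, and take the spherical constituent;
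\item move a mobile string without creating a link, possibly up to a limit.
\end{enumerate}
\end{corollary}

\begin{example}
Let $0\le\nu_1\le\dots\le\nu_n$, with $\nu_j\pm\nu_i\ne1$ for $i<j$ and $\nu_i\neq|m|$ for all $i$. All strings have length one, and the tail is empty. So $L_m(\nu)$ is unitary if and only if the following two conditions hold.
\begin{enumerate}
\item For each $j$, an even number of indices $i<j$ satisfy $\nu_i>|\nu_j-1|$, and each of them has $\nu_i+|\nu_j-1|<1$.
\item An even number of indices $i$ satisfy $\nu_i>|m|$, and each of them has $\nu_i+|m|<1$.
\end{enumerate}
For $m=\frac12$ this is the region $\nu_n<\frac12$. For $m=1$ it is the interlacing condition of \cite{BM2,Ba} for $Sp(2n)$. For large $|m|$ there are many further regions. One of them is given by $\nu_n<|m|$ and $\nu_{i+1}-\nu_i>1$ for all $i$.
\end{example}

\subsection{Other one-dimensional $W$-types}

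Consider the Iwahori-Matsumoto involution $w\mapsto\mathsf{sgn}(w)w$, $\epsilon_i\mapsto-\epsilon_i$. Consider also the isomorphism $\HH_{n,m}\cong\HH_{n,-m}$ which negates $t_n$ and fixes the other generators. Both commute with the star operation and preserve central characters. Together they permute the characters of $W$ transitively. Theorem \ref{t:main} therefore gives the following.

\begin{corollary}
Let $\nu\in\R^n$.
\begin{enumerate}
\item The simple $\HH_{n,m}$-module with central character $\nu$ which contains $(\emptyset,(1^n))$ is unitary if and only if $\cS^\pm(\nu)$ are admissible.
\item The simple modules with central character $\nu$ which contain $(\emptyset,(n))$ or $((1^n),\emptyset)$ are unitary if and only if the two systems formed with $-m$ in place of $m$ are admissible.
\end{enumerate}
\end{corollary}

\begin{remark}
For the affine Hecke algebra of type $C_n$ with three positive parameters, the reduction theorems of \cite{L,BM1} and \cite[\S2]{BC} express unitarity at an arbitrary central character in terms of real central characters of graded algebras. The factors that occur are of type $A$, where the answer is in \cite{T1}, or of the form $\HH_{k,m}$. Theorem \ref{t:main} supplies the answer for the latter factors in the spherical case. Through the transfer of unitarity in \cite{BC}, it also applies to the Bernstein components of $p$-adic groups treated there whose Hecke algebras have this type.
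\end{remark}

\end{document}
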